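# Optimal Deterministic Document Exchange

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that computes, from any $n$-bit string, a sketch of $O(k\log(n/k))$ bits. The string can be recovered in deterministic polynomial time from the sketch and any string within edit distance $k$. The size is optimal up to a constant factor for all $k\le n/2$, which settles the deterministic form of a 1991 question of Orlitsky. As a consequence, we obtain explicit binary codes that correct an $\varepsilon$ fraction of insertions and deletions at rate $1-O(\varepsilon\log(1/\varepsilon))$. One of the tools also improves the redundancy of polynomial-time break-resilient codes.

## 1. Introduction

An *edit* is the insertion or deletion of one symbol, so a substitution counts as two edits. Write $\mathrm{ed}$ for edit distance. In *document exchange*, Alice holds $x\in\{0,1\}^n$ and Bob holds $y$ with $\mathrm{ed}(x,y)\le k$. Both know $n$ and $k$. Alice sends one message, the *sketch*, from which Bob must recover $x$.

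### Previous results

The optimal sketch size is $\Theta(k\log(n/k))$, as is the optimal redundancy of a code correcting $k$ edits [13, 15]. Orlitsky [15] asked whether this size can be attained efficiently. To our knowledge, the best polynomial-time results for general $k$ are as follows.

| Task | Sketch size or redundancy | Source |
|---|---|---|
| Randomized sketch, $y$ independent of the coins | $O(k\log(n/k))$ | Haeupler [10] |
| Deterministic sketch; systematic code | $O(k\log^2(n/k))$ | Cheng, Jin, Li and Wu [4]; Haeupler [10] |
| Non-systematic code | $O(k\log n)$ | Cheng, Jin, Li and Wu [4] |

The deterministic bound improved on Belazzougui's $O(k^2+k\log^2 n)$ [2]. For $k=\varepsilon n$ it gives rate $1-O(\varepsilon\log^2(1/\varepsilon))$. Constructions with good leading constants, such as [19] and the recent $2k\log n+O_k(1)$ codes of [8], run in polynomial time only for fixed $k$.

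### New results

**Theorem 1.** For all $1\le k\le n/2$, there is a deterministic document exchange protocol with sketch size $O(k\log(n/k))$. It is correct for all $x$ and $y$ with $\mathrm{ed}(x,y)\le k$. Both parties run in time $n^{O(1)}$, with an exponent independent of $k$.

**Corollary 2.** For all $1\le k\le n/2$, there is a systematic binary code with $n$ message bits that corrects $k$ edits with redundancy $O(k\log(n/k))$. Construction, encoding and decoding take deterministic time $n^{O(1)}$. In particular, an $\varepsilon$ fraction of edits can be corrected at rate $1-O(\varepsilon\log(1/\varepsilon))$.

Our starting point was the paper of Wang, Sima and Raviv [22] on *break-resilient codes*. Here a codeword is cut at up to $t$ places, and the decoder receives the oriented fragments in no particular order. They obtain redundancy $O(t\log n\log\log n)$, and the block-edit codes of [5] give $O(t\log n\log\log\log n)$. Wang [21] obtains $O(t\log n)$, with running time exponential in $t$. We add the following secondary result, which still leaves a factor $\log^* n$.

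**Theorem 3.** For all $1\le t\le n$, there is a binary code with $n$ message bits that is resilient to $t$ breaks, has redundancy $O(t\log n\log^* n)$, and can be encoded and decoded in deterministic time $n^{O(1)}$.

We have not optimized the constants or the exponents of the running times, which are large.

### The method

The construction of [22] shows two obstacles common to this subject. It needs a string without long repeats, and it pays for the adversary's whole budget at every level of a hierarchy. For edits, we remove both obstacles in three steps.

1. **Learn the frequent substrings at all scales at once** (Sections 4 and 5). We let the threshold for "frequent" increase with the scale. Occurrence counts can only decrease as a substring grows, so one edit affects the thresholds at only $O(1)$ scales. The minimal infrequent substrings then serve as anchors.
2. **Reconcile all blocks without aligning them** (Section 6). A linear program over fractional alignments reduces the cost per edit from $\log n$ to $\log(n/k)$.
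3. **Fill the gaps between anchors** (Section 7). Each gap consists of $\mathrm{polylog}(n/k)$ pieces with short descriptions, so a constant number of refinement rounds suffices.

Several ingredients come from earlier work. Lemma 6 is a variant of locally consistent parsing and synchronizing sets [6, 12, 16]. Describing a walk by its exit lists goes back to [1]. Refinement using syndromes of hash values is from [11], and its analysis through self-matchings follows [4, 10]. Section 6 uses the fourth moment method [3].

## 2. Preliminaries

Logarithms are binary and intervals are half-open. We write $z[I]$ for the substring on an interval $I$, and $I+s$ for the shifted interval. Statements about $z[I+s]$ concern only shifts for which it is defined. All algorithms are deterministic and run in time $n^{O(1)}$.

Put $Q=\lceil n/k\rceil$. Fix a large integer $c$, then a small $\alpha>0$, then a large $Q_0$. If $Q<Q_0$, Alice sends $x$. Otherwise set
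$$
B=\begin{cases}n&\text{if }Q>n^\alpha,\\ Q^c&\text{if }Q\le n^\alpha,\end{cases}
\qquad L=\lceil\log B\rceil .
$$
Cut $x$ into *blocks* $x_1,\dots,x_m$ of length $B$, the last possibly shorter. In both cases
$$
L=\Theta(\log(n/k)),\qquad n\le kB,\qquad (m-1)L\le k. \tag{1}
$$
Our budget is $O(kL)$ bits, and $L$ may be assumed large. The implicit constants in Sections 3–5 do not depend on $c$ or $\alpha$.

We use three standard tools.

**Small-bias strings [14].** A seed of $O(\log(N/\beta))$ bits efficiently generates $N$ bits such that any $t$ linearly independent affine conditions over $\mathbb F_2$ hold with probability at most $2^{-t}+\beta$.

**Expanders [7].** For every square $M$ and $0<\lambda\le1/2$, there are $T=\lambda^{-O(1)}$ explicit permutations of $[M]$ whose average has operator norm at most $\lambda$ on mean-zero vectors. We may take $T$ to be a power of two.

**Syndromes.** A vector of $N$ symbols of $\gamma$ bits has a syndrome of $O(K(\gamma+\log(2+N/K)))$ bits. The vector can be recovered from its syndrome and any vector within Hamming distance $K$. Both operations take time $\mathrm{poly}(N,2^\gamma)$.

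Here is why such syndromes exist for all parameters. We may assume that $K\le N$ is a power of two. Take the least power of two $q\ge\max(8,2^\gamma,1+N/K)$. If $K\le q$, use a Reed–Solomon code over $\mathbb F_{q^2}$. Otherwise let $q^{e-1}<K\le q^e$. The $e$-th field of the Garcia–Stichtenoth tower [9] has genus at most $q^e$ and $q^e(q-1)$ evaluation places. Its one-point codes are constructible in polynomial time [18].

The last step of the tower is Galois of degree $q$. It is totally ramified at infinity, and its group acts freely on the evaluation places. The fixed field of a subgroup of order $q^e/K$ therefore has $K(q-1)\ge N$ evaluation places and, by Riemann–Hurwitz, genus at most $K$. Its one-point codes of degree at most $6K$ are computed as the subcodes constant on orbits. With the code of degree $6K$ as parity checks, the basic algorithm of [20] corrects $K$ errors.

## 3. Fingerprints

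The *variation* of a sequence $(s_j)$ is $\sum_j|s_j-s_{j-1}|$.

**Lemma 4.** Suppose each block $j$ has a seed, uniform in an explicit set of polynomial size. For each integer $s$, let "$(j,s)$ is bad" be an efficiently decidable event that depends only on this seed and has probability at most $B^{-10}$. Then Alice can choose the seeds so that every integer sequence $0=s_0,s_1,\dots,s_m$ of variation at most $6k$ has $O(k/B)$ bad pairs $(j,s_j)$.

*Proof.* Put $\Delta=B^2$. Let $Z_{j,\sigma}$ indicate that $(j,s)$ is bad for some $s$ with $|s-\sigma\Delta|\le\Delta$. Then $\mathbb E Z_{j,\sigma}\le3B^{-8}$. Summing over integer sequences with $\sigma_0=0$ and $|\sigma_j|\le n$, define
$$
\Psi=\sum_\sigma\prod_{j=1}^m B^{-2|\sigma_j-\sigma_{j-1}|}\,2^{Z_{j,\sigma_j}}.
$$
For independent seeds, $\mathbb E\Psi\le(1+O(B^{-2}))^m$. Dynamic programming computes the conditional expectations of $\Psi$. Alice can therefore fix the seeds one at a time so that $\log\Psi=O(m/B^2)$.

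Given $(s_j)$, keep $\sigma_j=\sigma_{j-1}$ if $|s_j-\sigma_{j-1}\Delta|\le\Delta$. Otherwise reset $\sigma_j$ to an integer nearest $s_j/\Delta$. Between consecutive resets, $s$ moves by some $\delta\ge\Delta/2$, while $\sigma\Delta$ moves by at most $\delta+\Delta\le3\delta$. Thus $\sigma$ has variation at most $18k/B^2$. Its term in $\Psi$ shows that
$$
\sum_jZ_{j,\sigma_j}\le 36kL/B^2+\log\Psi=O(k/B).
$$
Every bad pair $(j,s_j)$ is counted on the left. ∎

Let $\mathcal S_j$ consist of all strings of length at most $L$, and all prefixes of length at most $B$ of $uuu\cdots$, for nonempty substrings $u$ of $x_j$. It has size $O(B^3)$ and contains every substring of $x_j$.

The *fingerprint* $F_j(w)$ is the integer with binary expansion $1w$, reduced modulo a prime $p_j$. Call $(j,s)$ *$F$-bad* if some interval $I$ in block $j$ has $x[I+s]\ne x[I]$ but $F_j(x[I+s])=F_j(x[I])$.

**Lemma 5.** Alice can choose $O(L)$-bit primes $p_j$ such that each $F_j$ is injective on $\mathcal S_j$ and the conclusion of Lemma 4 holds for $F$-bad pairs.

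*Proof.* Two distinct strings of length at most $B$ collide for at most $B+1$ primes. Hence all but $O(B^7)$ of the first $B^{20}$ primes give injectivity. Use these primes as the seed set. A given pair $(j,s)$ is $F$-bad for $O(B^3)$ of them, so Lemma 4 applies. ∎

## 4. Words and atoms

A position $p$ of a two-way infinite string $z$ is *periodic at scale $\ell$* if $z[p-2\ell,p+2\ell)$ has a period at most $\ell$.

**Lemma 6 (marks).** Let $\ell\ge2$ be a power of two, and let symbols have $\gamma$ bits. There is an efficient rule for marking positions, with parameters $2\ell\le\rho=O(\ell)$ and $D=O(\ell\log(\ell\gamma))$, such that:

1. whether $p$ is marked depends only on $z[p-\rho,p+\rho)$;
2. marks are at least $\ell$ apart;
3. every non-periodic position is within distance $D$ of a mark.

*Proof.* Let $S_0$ be the set of non-periodic positions. Give $p\in S_0$ the identifier $z[p-2\ell,p+2\ell)$. Distinct points of $S_0$ within distance $\ell$ have distinct identifiers.

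For $t=0,\dots,\log\ell-1$, suppose the points of $S_t$ are at least $2^t$ apart. Join points at distance less than $2^{t+1}$. This gives disjoint paths, properly colored by the identifiers.

Apply two rounds of Cole–Vishkin recoloring [6]. In one round, the new color of a point is the first bit index at which its color differs from that of its right neighbor, together with its own bit there. A point with no right neighbor uses index zero. The resulting coloring is proper and has $O(\log(\ell\gamma))$ colors.

Let $S_{t+1}$ be the local minima of this coloring. They are at least $2^{t+1}$ apart. By following decreasing colors, every point of $S_t$ reaches $S_{t+1}$ within distance $O(2^t\log(\ell\gamma))$. Each decision uses only $S_t$ and the identifiers within distance $O(2^t)$. Mark $S_{\log\ell}$, and sum these bounds over $t$. ∎

In a finite string, we mark only positions whose determining window lies inside the string.

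Let $\eta$ be the power of two in $[L^2,2L^2)$, and put $\ell_i=\eta^{2i}$. The *levels* are the integers $i\ge1$ with $\ell_i\le B$. There are at most $L$ levels.

**Lemma 7 (words).** For each level $i$, there is an efficiently recognizable set of binary strings, the *level-$i$ words*, with the following properties in every two-way infinite string.

1. Level-$i$ words have length in $[\ell_i,\ell_{i+1})$.
2. If $p$ is non-periodic at scale $\ell_i$, then $[p,p+\ell_i)$ lies in an occurrence of a level-$i$ word.
3. Suppose a family of word occurrences has a common position, and no member lies inside a member of higher level. Then the family has $O(1)$ members.

*Proof.* Apply Lemma 6 at scale $\ell_i$, obtaining $\rho_i=O(\ell_i)$ and $D_i=O(L\ell_i)$. For a mark $p$, let $p^-$ be the larger of $p-D_i$ and the preceding mark, if any. Define $p^+$ symmetrically. The *core* of $p$ is $[p^--\rho_i,p^++\rho_i)$. Whether an interval is a core depends only on its content.

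Put $d_i=\ell_i/\eta$. A level-$i$ core, even when extended by $3d_i$ on both sides, is shorter than $d_{i+1}=\eta\ell_i$.

Call $e$ *safe for level $i$* if, for every $i'<i$, no level-$i'$ core has its right endpoint in $[e-3d_{i'},e]$. These right endpoints form a union of two $\ell_{i'}$-separated sets. So each lower level makes only $O(d_i/\eta)$ of any $d_i$ consecutive positions unsafe. As $\eta\ge L^2$, one of these positions is safe.

Extend a core with right endpoint $b$ to the first safe position at or after $b+d_i$. The new endpoint lies in $[b+d_i,b+2d_i)$. Extend to the left by the mirror-image rule. The lower-level cores consulted lie inside the extended interval, so being an extended core depends only on content. The level-$i$ words are these contents.

Property 1 is immediate. For property 2, use the core of a mark nearest to $p$.

For property 3, let $q$ be the common position. An extended level-$i$ core containing $q$ comes from a mark within $O(\ell_i)$ of $q$, or from the nearest further mark on either side. So each level contributes $O(1)$ members. We show that at most three levels occur.

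Let $W$ be a member of the lowest level. Every member of higher level meets $W$ without containing it, and so has an endpoint strictly inside $W$. If three higher levels occur, then two members, of levels $i'<i$, have endpoints of the same kind inside $W$. By symmetry, let these be right endpoints $e'$ and $e$. Then $|e-e'|<|W|<d_{i'}$. Also $e'\in[b+d_{i'},b+2d_{i'})$, where $b$ is the right endpoint of a level-$i'$ core. Hence $b\in[e-3d_{i'},e]$, contradicting the safety of $e$. ∎

Property 3 also holds in finite strings, since they can be extended arbitrarily.

We partition an interval of length $w\le B$ into *atoms* by a rule that depends only on $w$. Use coordinates $[0,w)$ and work from left to right. At position $p$, let $i$ be the largest level with
$$
\ell_{i+1}\le\min(p,w-p).
$$
The next atom is $[p,p+\ell_i)$. If there is no such level, it is $[p,\min(p+L,w))$.

An atom of level $i$ starts within $\ell_{i+2}$ of an end, and an atom of the second kind starts within $\ell_2$ of an end. So the number of atoms is $O(L\eta^4)$, which is at most
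$$
\tau:=L^{10}.
$$
Every atom except the last has length at least $L$.

**Lemma 8.** Let $I$ be an interval in block $j$, and let $\mathcal E$ be a set of substrings of $x_j$. Suppose $\mathcal E$ contains every word that occurs in $I$ after its first position and has a level $i$ with $\ell_{i+1}\le|I|$. Then $x[I]$ can be computed from $|I|$, $\mathcal E$, and the fingerprints of the atoms of $I$.

*Proof.* Decode the atoms from left to right. Consider an atom $[p,p+\ell_i)$. If $p$ is periodic at scale $\ell_i$, the atom is a periodic continuation of a suffix of the text already decoded. Otherwise it lies in a level-$i$ word. This word is shorter than $\ell_{i+1}$, so it lies strictly inside $I$ and belongs to $\mathcal E$. Every other atom has length at most $L$.

In each case we can list polynomially many members of $\mathcal S_j$ that include the atom. Its fingerprint identifies it. ∎

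## 5. A skeleton from a constant number of queries

A *query* is an efficiently computable map $f$ from binary strings of length at most $B$ to sets of $O(L)$-bit strings. We require that one edit of $z$ adds or removes $O(1)$ elements of $f(z)$, and that the empty string has $O(1)$ elements. Thus $|f(z)|=O(B)$.

We extend $f$ to longer strings by truncating them to length $B$. Truncation at most doubles edit distance, so for all strings $z,z'$,
$$
|f(z)\mathbin\triangle f(z')|=O(\mathrm{ed}(z,z')). \tag{2}
$$

**Proposition 9.** Each block $x_j$ has a set $\mathcal D_j$ of substrings and a partition into *segments* with the following properties.

1. Every word occurring in a segment after its first position belongs to $\mathcal D_j$.
2. Given $p_j$, the answers on $x_j$ to $O(1)$ adaptively chosen queries efficiently determine $\mathcal D_j$, the partition, and the fingerprint of each segment.

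*Proof.* Write $F=F_j$, and let $\#_z(w)$ be the number of occurrences of $w$ in $z$.

**The dictionary.** Let $\mathcal D=\mathcal D_j$ consist of the words $w$ satisfying
$$
\#_{x_j}(w)\ge2\tau i+\tau,\qquad\text{where $i$ is the level of $w$.}
$$
Every lower-level word occurring in a member of $\mathcal D$ also belongs to $\mathcal D$.

For $a\in[\tau]$, let $w^{(a)}$ be the $a$-th atom of $w$, or the empty string if there is none. The first query is
$$
f(z)=\bigl\{(F(w),|w|,a,F(w^{(a)})):\ w\text{ is a word of some level }i,\ a\in[\tau],\ \#_z(w)\ge2\tau i+a\bigr\}.
$$

To check that this is a query, let $z'$ differ from $z$ by one edit. The occurrences destroyed by the edit have a common position. By Lemma 7(3), each count therefore drops by $O(1)$. An element of $f(z)\setminus f(z')$ comes from a pair $(w,a)$ with
$$
\#_z(w)\ge2\tau i+a>\#_{z'}(w).
$$
Call such a word $w$ *critical*. It has a destroyed occurrence, it accounts for $O(1)$ values of $a$, and
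$$
2\tau i<\#_z(w)<2\tau(i+1). \tag{3}
$$
If $w$ is a substring of $w'$, then $\#_z(w)\ge\#_z(w')$. So (3) shows that no critical word occurs inside a critical word of higher level. By Lemma 7(3), there are $O(1)$ critical words. The same argument bounds $f(z')\setminus f(z)$.

Since $F$ is injective on substrings of $x_j$, the members of $\mathcal D$ are exactly the words for which $f(x_j)$ contains all $\tau$ tuples. Lemma 8 recovers them in increasing order of level.

**Anchors.** From now on $\mathcal D$ is fixed and known. An *anchor* in a string $z$ is an occurrence of a word $w\notin\mathcal D$ such that every lower-level word occurring in $w$ belongs to $\mathcal D$. Its *name* is $F(w)$. No anchor lies inside one of higher level. By Lemma 7(3), an edit destroys or creates $O(1)$ anchors.

Order the anchors by starting position, breaking ties by length. Let their names be $u_1,\dots,u_s$, and add special names $u_0$ and $u_{s+1}$ for the start and end. Cutting $z$ at the starting positions gives segments $G_0,\dots,G_s$, some possibly empty. Every occurrence of a word outside $\mathcal D$ contains an anchor, which proves property 1.

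For each name $u$, its *exit list* $E_u(z)$ consists of the records
$$
(u_{t+1},\,|G_t|,\,F(G_t))\qquad\text{for which }u_t=u,
$$
in increasing order of $t$. These lists determine the whole sequence of records: start at $u_0$, and repeatedly read the first unread record in the list of the current name.

Anchors that survive an edit keep their relative order, and all but $O(1)$ records are unchanged. The lists therefore have the following property.

> $(*)$ Names and entries have $O(L)$ bits, the empty string gives $O(1)$ entries, and one edit of $z$ causes $O(1)$ edits in all the lists together.

For $z=x_j$, every list has length at most $3\tau L\le L^{12}$, because anchors are not in $\mathcal D$.

**Learning short lists.** Consider any family of lists satisfying $(*)$ whose lists for $x_j$ have length at most $N\le L^{12}$. Ask the query
$$
z\mapsto\{(u,e):e\text{ is an entry of }E_u(z)\}.
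$$
If $N\le1$, we are done. Otherwise replace each entry of $E_u(z)$ by its rank among the distinct entries of $E_u(x_j)$, or by zero if it is not one of them. Entries now have $O(\log L)$ bits.

Cut each renamed list at the marks of Lemma 6, with $\sqrt L\le\ell<2\sqrt L$. One edit changes $O(1)$ pieces. Within a piece, every position farther than $D+\rho$ from both ends is periodic. By the Fine–Wilf theorem, the windows at these positions have a common least period, which is at most $\ell$. A piece is therefore determined by its length, this period, and its first and last $D+\rho$ entries. This description takes $O(L+\sqrt L\log^2L)=O(L)$ bits.

The lists of descriptions again satisfy $(*)$. For $x_j$, they determine the previous lists and have length at most $\max(1,N/\sqrt L)$. After at most 24 repetitions their length is at most one. ∎

## 6. Answering a query on every block

**Proposition 10.** Let $f_1,\dots,f_m$ be queries known to both parties. Alice can send $O(kL)$ bits from which Bob computes every $f_j(x_j)$.

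*Proof.* Represent sets by indicator vectors of length $2^{O(L)}$. If $B=n$, then (2) shows that $f_1(y)$ is within Hamming distance $O(k)$ of $f_1(x)$, and a syndrome suffices.

Assume now that $B=Q^c$. The difficulty is that Bob does not know where the blocks lie in $y$.

**Step 1: approximate alignments.** Put $R=\lceil\log n/\log Q\rceil$ and $g=B/Q$. Let $m'$ be the least square with $m'R\ge m$. Add empty blocks, with empty queries, to obtain $m'$ *groups* of $R$ consecutive blocks. Let $r$ be the least square at least $Rg$. Then
$$
M:=m'r=\Theta(k),\qquad r\ge Q^{c-2}\log n.
$$

A *cut* of a string $z$ is a sequence $a_0\le\dots\le a_R$ in $[0,|z|]$. Its *span* is $a_R-a_0$. Apply the $R$ queries of group $\nu$ to the strings $z[a_{i-1},a_i)$, and concatenate the results. This gives a vector
$$
\Phi_\nu(z,a)\in\{0,1\}^N,\qquad N=R\,2^{O(L)},
$$
of weight $O(RB)=O(Qr)$.

A *selection* consists of one cut for each group, with each cut ending no later than the next begins. Its vector is the concatenation of the vectors $\Phi_\nu$. A cut or selection is *on the grid* if all its positions are multiples of $g$. The true blocks form a selection in $x$ with spans at most $RB$. Its vector $v=(v_1,\dots,v_{m'})$ is what Bob must learn.

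> **Transfer.** Given a selection in $x$ or $y$ with spans at most $\Lambda RB$, there is a grid selection in the other string with spans at most $(\Lambda+2)RB$ whose vector is within $\ell_1$-distance $O(k)$.

To see this, map all cut positions along a fixed optimal alignment path of $x$ and $y$. Corresponding substrings have total edit distance at most $k$, so (2) applies. If a span becomes larger than $(\Lambda+1)RB$, that group accounts for at least $RB$ edits. Collapse its cut to its first position, which changes the vector by $O(RB)$. Finally, round all positions down to the grid, at total cost $O(m'Rg)=O(k)$.

Let $U$ consist of the vectors $v_\nu$ and all $\Phi_\nu(x,a)$ for grid cuts of span at most $5RB$. The number of such cuts is at most
$$
(n+1)\binom{5QR+R}{R}=n^{O(1)},
$$
with an absolute exponent. So Alice can list $U$.

**Step 2: cells.** Alice partitions $[N]$ into $r$ *cells*. Put $\kappa=Q^3$. For $u\in U$, let $\bar u$ retain only the first $\kappa$ ones in each cell. She can ensure that
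$$
\|u-\bar u\|_1=O(r)\qquad\text{for all }u\in U. \tag{4}
$$

Assign the coordinates to cells in order. For each $u$, at most a $1/Q$ fraction of the cells already hold $\kappa$ of its ones. Let $a_u$ count its discarded ones and $b_u$ its unassigned ones. Assigning the next coordinate at random does not increase
$$
\sum_{u\in U}2^{a_u}(1+1/Q)^{b_u}
$$
in expectation, so Alice chooses a cell that does not increase it. The initial value is $|U|2^{O(r)}=2^{O(r)}$, which proves (4).

Write $\bar U=\{\bar u:u\in U\}$, $\bar v=(\bar v_1,\dots,\bar v_{m'})$, and $\mathcal K=(\operatorname{conv}\bar U)^{m'}$.

**Step 3: a linear map.** Take expanders on $[m']$ and $[r]$ with $\lambda=1/\kappa$, and form their tensor product. This gives $T=Q^{O(1)}$ permutations $(\pi_t,\pi'_t)$ of $[m']\times[r]$. Their average $\mathsf P$ has norm at most $1/\kappa$ on mean-zero vectors. The exponent in $T$ does not depend on $c$.

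Give each coordinate $p$ a uniform pair $(t(p),\xi(p))\in[T]\times\{\pm1\}$. Within a cell, generate these pairs four-wise independently from a seed of $O(\log n)$ bits. Different cells use independent seeds. For $w\in\mathbb R^N$ and $u=(u_1,\dots,u_{m'})$, define
$$
X_{b,t}(w)=\sum_{\substack{p\text{ in cell }b\\t(p)=t}}\xi(p)w_p,
\qquad
(Au)_{\nu,b}=\sum_{t=1}^T X_{\pi'_t(b),t}(u_{\pi_t(\nu)}).
$$
Each column of $A$ has exactly one nonzero entry, equal to $\pm1$. Hence $\|Ae\|_1\le\|e\|_1$ for all $e$. We claim that Alice can fix the seeds so that
$$
\|u\|_2^2\le32\left(M+\frac{\|Au\|_1^2}{M}\right)\qquad\text{for all }u\in\mathcal K-\mathcal K. \tag{5}
$$

*Moments.* Fix such a $u$, and put $S=\|u\|_2^2$. Its entries lie in $[-1,1]$. Let $E_{\nu,b}\le2\kappa$ be the squared norm of $u_\nu$ on cell $b$, and put $V=\mathsf PE$. Then
$$
\sum_{\nu,b} V_{\nu,b}=S,\qquad
\|V\|_2^2\le S^2/M+\kappa^{-2}\|E\|_2^2\le S^2/M+S.
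$$
The entry $(Au)_{\nu,b}$ is a sum of four-wise independent mean-zero variables in $[-1,1]$, one for each $p$. Their total variance is $V_{\nu,b}$, so the fourth moment of the sum is at most $3V_{\nu,b}^2+V_{\nu,b}$. Therefore
$$
\mathbb E\|Au\|_2^2=S,\qquad \mathbb E\|Au\|_4^4\le3S^2/M+4S. \tag{6}
$$

*Fixing the seeds.* For $d\in\{2,4\}$, $t_1,\dots,t_d\in[T]$ and $w^1,\dots,w^d\in\bar U$, consider
$$
G=\sum_{b=1}^r\prod_{i=1}^d X_{\pi'_{t_i}(b),t_i}(w^i).
$$
There are $n^{O(1)}$ such quantities. One seed affects at most four summands, so it changes $G$ by at most $8\kappa^4$. Each summand depends on at most four seeds, so conditional expectations are computable.

Fix the seeds in order, and let $\delta_{G,b}$ be the change in the conditional expectation of $G$ at step $b$. Alice chooses each seed so as not to increase the martingale
$$
\sum_G\sum_\pm\prod_{b\text{ fixed}}(1\pm\theta\delta_{G,b}),
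\qquad \theta=\Theta\bigl(\kappa^{-4}\sqrt{(\log n)/r}\bigr).
$$
Since $\ln(1+a)\ge a-a^2$ for $|a|\le1/2$, every $G$ then satisfies
$$
|G-\mathbb EG|=O(\kappa^4\sqrt{r\log n})\le r/T^4.
$$
The last inequality holds when $c$ is large enough.

By multilinearity, the deviation is at most $16r/T^4$ when each $w^i$ lies in $\operatorname{conv}\bar U-\operatorname{conv}\bar U$. The quantity $\|Au\|_d^d$ is a sum of $m'T^d$ such expressions. Thus (6) gives, simultaneously for all $u\in\mathcal K-\mathcal K$,
$$
\|Au\|_2^2\ge S-16M,\qquad \|Au\|_4^4\le3S^2/M+4S+16M.
$$
If $S\ge32M$, Hölder's inequality yields
$$
(S/2)^3\le\|Au\|_2^6\le\|Au\|_1^2\,\|Au\|_4^4\le\|Au\|_1^2\cdot4S^2/M.
$$
This proves (5).

**Step 4: the message.** Alice sends three things.

- The cell and the pair $(t(p),\xi(p))$ of every $p\in[N]$. This takes $O(N\log n)\le\sqrt n\le k$ bits when $\alpha$ is small enough.
- The vector $A\bar v$. It has $M$ integer entries of magnitude at most $T\kappa$, so it takes $O(kL)$ bits.
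- A syndrome of $v$ for $O(k)$ errors. Since $m'N\le k2^{O(L)}$, this takes $O(kL)$ bits.

Let $\mathcal P$ be the convex hull of the vectors of grid selections in $y$ with spans at most $3RB$. These selections are the source–sink paths of a polynomial-size layered graph whose vertices are cuts. So $\mathcal P$ is a linear image of a flow polytope. By linear programming, Bob finds $w\in\mathcal P$ minimizing $\|Aw-A\bar v\|_1$.

By (4) and transfer from $x$ to $y$, the minimum is $O(k)$. By (4), transfer from $y$ to $x$, and convexity, some $w'\in\mathcal K$ has $\|w-w'\|_1=O(k)$. Hence $\|A(w'-\bar v)\|_1=O(k)$, and (5) gives $\|w'-\bar v\|_2^2=O(k)$.

The vectors $w-w'$ and $\bar v-v$ have entries in $[-1,1]$ and $\ell_1$-norm $O(k)$. It follows that $\|w-v\|_2^2=O(k)$. Rounding the coordinates of $w$ gives $v$ with $O(k)$ errors, which the syndrome corrects. ∎

## 7. Refinement

A *guess* for a partition $\Pi$ of $[0,n)$ assigns a string of length $|I|$ to each part $I$. It must equal $x[I]$ for all but $O(k)$ parts. Put $b=\lceil\sqrt L\rceil$.

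**Proposition 11.** Let $\Pi$ be a partition into intervals, each inside one block, known to both parties.

1. From $y$ and the fingerprints of all parts, Bob can compute a guess for $\Pi$.
2. Let a known partition $\Pi'$ divide each part into at most $b$ intervals, all but the last of length at least $L$. Alice can send $O(kL)$ bits with which Bob turns any guess for $\Pi$ into a guess for $\Pi'$.

*Proof.* We prove part 2 and obtain part 1 along the way. Call the parts of $\Pi$ *parents* and those of $\Pi'$ *children*.

**Short hashes.** A *short hash* is a binary $14b\times B$ matrix, applied to strings padded with zeros. We generate such matrices from small-bias strings with $\beta=B^{-14}$, so seeds have $O(L)$ bits. Each parent has two short hashes.

The first is chosen locally. For a string $w$ indexed by a parent $P$, take the first seed whose hash distinguishes $w[C]$ from $w[C+s]$ whenever $C$ is a child of $P$,
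$$
|s|\le2L,\qquad C+s\subseteq P,\qquad\text{and}\qquad w[C+s]\ne w[C].
$$
Such a seed exists because $b(4L+1)(2^{-14b}+\beta)<1$. We call its hash the *local hash* of $w$.

The second is a hash $h_P$. All the matrices $h_P$ in one block are disjoint portions of one small-bias string. To choose its seed, we need two definitions.

- $P$ *recurs at* $\sigma$ if $x[P+s]=x[P]$ for some $s$ with $|s-\sigma|\le L$.
- $P$ *collides at* $\sigma$ if, for some child $C$ and some $s$ with $|s-\sigma|\le L$, the strings $x[C+s]$ and $x[C]$ differ but have the same $h_P$-value.

Call $(j,\sigma)$ *$h$-bad* if some run of consecutive parents in block $j$ contains at most $L$ parents that do not recur at $\sigma$, and at least $b$ of those collide at $\sigma$.

Recurrence does not depend on the seed. There are at most $B^2$ runs. In each, there are at most $(Lb(2L+1))^b\le B$ ways to choose $b$ non-recurring parents, with a child and a shift for each. Such a choice gives collisions with probability at most $2^{-14b^2}+\beta\le2B^{-14}$. So $(j,\sigma)$ is $h$-bad with probability at most $B^{-10}$. Alice chooses the seeds by Lemma 4 and sends them.

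**Labels.** The *label* of a string $w$ at $P$ consists of its fingerprint, the seed of its local hash, and both short hash values of each child. It has $O(L+b^2)=O(L)$ bits. Bob computes labels from his guess, and all but $O(k)$ are correct. By (1), a syndrome of $O(kL)$ bits gives him all the true labels.

**Placements.** A *placement* in a string $z$ assigns shifts to some of the children. The shifted intervals must lie in $z$, be disjoint, and keep their original order. The substring assigned to each placed child must have that child's two true short hash values.

A placement also declares some parents *verified*. All children of a verified parent $P$ must be placed with a common shift $s$, and $z[P+s]$ must have the true fingerprint of $P$.

The *cost* is the number of unplaced children, plus the number of unverified parents, plus the variation of the sequence of shifts preceded by zero.

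A placement can be carried across one edit of $z$. Drop the child whose interval is hit, if any. Cancel the verification of the parent whose interval is hit, if any. Adjust the later shifts by one. The remaining children keep their assigned substrings, and the cost rises by at most three.

The identity placement in $x$ has cost zero, so some placement in $y$ has cost at most $3k$. Bob finds one by dynamic programming, recording the last placed child and its shift. At each parent he either verifies it as a whole, or pays one and treats its children separately. His new guess consists of the assigned substrings, with zeros for unplaced children.

For the analysis, carry his placement back to $x$, where it has cost at most $6k$. It suffices to show that this placement has only $O(k)$ *wrong* children, meaning placed children $C$ with shift $s$ and $x[C+s]\ne x[C]$.

**Verified parents.** Call block $j$ *spoiled* if one of its children has a shift $s$ for which $(j,s)$ is $F$-bad or $h$-bad. For each kind of badness, choose one offending shift in each affected block, and repeat the preceding choice in the other blocks. This sequence has variation at most $6k$. By Lemma 4, there are $O(k/B)$ spoiled blocks, containing $O(k)$ children in total.

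In every other block, a verified parent with shift $s$ satisfies $x[P+s]=x[P]$. This already proves part 1: take $\Pi'=\Pi$ and omit the short hashes.

**Unverified parents.** Scan the placed children from left to right, keeping a reference shift $\sigma$, initially zero. Start a new *stretch* whenever the block changes or the current shift differs from $\sigma$ by more than $L$. On doing so, reset $\sigma$ to the current shift. By (1), the number of stretches after the initial one is at most
$$
6k/L+m-1=O(k/L).
$$
Parents with placed children in more than one stretch therefore contribute $O(bk/L)=O(k)$ children.

Every remaining wrong child belongs to an unverified parent $P$, in an unspoiled block, whose placed children lie in one stretch. Let $\sigma$ be the reference shift of that stretch. There are two cases.

*Case 1: $P$ recurs at $\sigma$.* Say $x[P+s_0]=x[P]$, with $|s_0-\sigma|\le L$. Let a child $C$ have shift $s$, so that $|s-s_0|\le2L$. If $C$ avoids the first and last $2L$ positions of $P$, then $C+s-s_0\subseteq P$ and
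$$
x[C+s]=x[C+s-s_0].
$$
The local hash forces this string to equal $x[C]$. So $P$ has $O(1)$ wrong children. There are at most $6k$ unverified parents, so this case contributes $O(k)$.

*Case 2: $P$ does not recur at $\sigma$.* Then the stretch is not the initial one, since every parent recurs at zero. So $\sigma$ is the shift of a child in the same block $j$, and $(j,\sigma)$ is not $h$-bad. Also, $P$ collides at $\sigma$, since it has a wrong child.

Consider the run of parents from the first to the last that has placed children in this stretch and in no other. Suppose the run contains $N$ parents that do not recur at $\sigma$. All of them are unverified. Split the run into at most $N/L+1$ runs, each with at most $L$ non-recurring parents. In each, fewer than $b$ of those parents collide. So the stretch contributes at most
$$
b^2(N/L+1)=O(N+L)
$$
wrong children in this case. Runs from different stretches are disjoint, so the values of $N$ sum to at most $6k$. There are $O(k/L)$ non-initial stretches, so the total is $O(k)$. ∎

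## 8. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* The sketch has four parts.

1. Alice sends the primes of Lemma 5.
2. She sends the messages of Proposition 10 for the $O(1)$ rounds of queries in Proposition 9. Bob learns the dictionaries, the partition $\Pi_0$ into nonempty segments, and their fingerprints. By Proposition 11(1), he obtains a guess for $\Pi_0$.
3. For $1\le t\le20$, let $\Pi_t$ group the atoms of each segment into consecutive runs of $b^{20-t}$ atoms, the last run possibly shorter. Since $b^{20}\ge\tau$, Proposition 11(2) applies to each pair $\Pi_{t-1},\Pi_t$. Alice sends these twenty messages, and Bob obtains a guess for the partition into atoms.
4. She sends a syndrome of the fingerprints of the atoms, for $O(k)$ errors. Bob corrects the fingerprints of his guess. By Proposition 9(1) and Lemma 8, he then recovers every segment.

Every query and partition depends only on $x$, $n$ and $k$, so Alice computes the whole sketch without interaction. It consists of $O(1)$ messages of $O(kL)=O(k\log(n/k))$ bits each. ∎

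*Proof of Corollary 2.* We use the standard reduction [4, 10]. Schulman and Zuckerman [17] give binary codes of constant rate that correct a constant fraction of edits, with polynomial-time construction, encoding and decoding.

Take the sketch of $x$ for distance $2k$, or $x$ itself if $k>n/4$. Pad it to a fixed length that is at least a sufficiently large multiple of $k$. Encode it with such a code, and append the result to $x$.

After $k$ edits, the first $n$ received bits are within distance $2k$ of $x$. The remaining bits are within distance $2k$ of the encoded sketch. Decode the sketch, and then recover $x$. ∎

## 9. Proof of Theorem 3

Assume $n$ is large, and let $\ell$ be the least power of two at least $4\log n$.

**Masking.** As in [4], add a small-bias string to the message modulo two. Choose it so that all length-$\ell$ windows of the result $z$ are distinct and nonzero. Each of the at most $n^2$ possible failures imposes $\ell$ independent affine conditions. With $\beta=n^{-4}$, a suitable seed of $O(\log n)$ bits therefore exists, and exhaustive search finds it. No position of $z$ is periodic at scale $\ell$.

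**Links.** In Lemma 6, use $O(\log^*n)$ recoloring rounds instead of two, so that only $O(1)$ colors remain. The same proof gives $D=O(\ell)$ and $\rho=O(\ell\log^*n)$.

For consecutive marks $p<p'$, call $z[p,p'+\ell)$ a *link*. Links have $O(\log n)$ bits. Since the windows of $z$ are distinct, the links chain together uniquely by their length-$\ell$ overlaps. So the set of links, together with the first and last $\rho+O(\ell)$ bits, determines $z$.

**Encoding.** The header consists of the seed, these end bits, and a syndrome of the indicator vector of the set of links, for $O(t\log^*n)$ errors. It has $O(t\log^*n)$ symbols of $\ell$ bits. Extend it by $t$ Reed–Solomon parity symbols.

Write each symbol and its $\ell$-bit index as a *packet*: first $0^\ell1$, then the $2\ell$ data bits, each followed by a $1$. The codeword is the concatenation of the packets, followed by $z$. Its redundancy is $O(t\log n\log^*n)$.

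**Decoding.** The occurrences of $0^\ell$ in the codeword are exactly the starts of packets. At most $t$ packets are broken, so the decoder recovers the header.

It then computes links inside each fragment. It keeps a link only if the link obeys the length bound, and the preceding $7\ell$ bits lie in the fragment and contain no $0^\ell$. Every kept link starts in $z$.

The resulting set differs from the true set only by links within distance $O(\rho)$ of a break or of the start of $z$. Marks are at least $\ell$ apart, so there are $O(t\rho/\ell)=O(t\log^*n)$ differences. The syndrome corrects them. The decoder assembles $z$ and removes the mask. ∎
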